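\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\EQ}{\mathrm{EQ}}
\newcommand{\LP}{\mathrm{LP}}

\title{On Rational Equilibria in Markets with Production:\\
the Largest Class, and Hardness for Three Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garg and Vazirani gave a linear complementarity problem (LCP) and a complementary pivot algorithm for Arrow-Debreu markets with separable, piecewise-linear concave (SPLC) utilities and production. They deduced rationality of equilibria and PPAD-completeness. These results were later extended to Leontief-free markets. We determine how far they can be extended.

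Call a production set, or the hypograph of a utility function, \emph{polybasic} if at most two coordinates change along each of its edges. For polybasic markets we obtain an LCP formulation, a complementary pivot algorithm, rationality, membership in PPAD and oddness. The class cannot be enlarged: any other polyhedral production set or PLC utility function, together with suitable linear agents, forms a market without a rational equilibrium.

We also find the number of agents at which hardness begins. With two agents, an exact equilibrium can be computed in polynomial time for arbitrary PLC utilities and polyhedral production. With three, the problem is PPAD-complete for linear utilities and SPLC production. Three-agent exchange markets with PLC utilities are PPAD-hard as well, which answers a question of Devanur and Kannan (2008).
\end{abstract}

\section{Introduction}

A pivoting algorithm returns rational numbers, so it can solve a class of markets exactly only if the class has rational equilibria. Eaves \cite{Eaves} gave such an algorithm for linear exchange markets, and Garg, Mehta, Sohoni and Vazirani \cite{GMSV} gave one for separable, piecewise-linear concave (SPLC) utilities. Garg and Vazirani \cite{GV} added SPLC firms. They captured the equilibria by a linear complementarity problem (LCP), proved that complementary pivoting finds one, and concluded that the problem is PPAD-complete. Garg, Mehta and Vazirani \cite{GMV} carried this over to the non-separable class of Leontief-free utilities and production sets. On the other hand, a single Leontief firm can make every equilibrium irrational \cite{GV}.

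This paper locates the boundary. We call a market \emph{polybasic} if every edge of every production set, and of the hypograph of every utility function, has a direction with at most two non-zero coordinates. SPLC and Leontief-free markets are polybasic, and so are markets built from generalized flow networks or polymatroids. Under the two sufficiency conditions of \cite{GV}, and without their \emph{enough demand} assumption, we show that the equilibria of a polybasic market are captured by an LCP of polynomial size (Theorem~\ref{thm.lcp}). We give a complementary pivot algorithm that finds an exact rational equilibrium (Theorem~\ref{thm.alg}). It follows that the problem is in PPAD (Theorem~\ref{thm.ppad}). Non-degenerate markets have an odd number of equilibria (Theorem~\ref{thm.odd}).

Conversely, \emph{every} production set or utility function that is not polybasic destroys rationality in the company of suitable linear agents (Theorem~\ref{thm.irr}). So among the classes that contain the linear utilities, ours is the unique largest one with rational equilibria.

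We then strengthen the hardness result of \cite{GV}. Their reduction needs an unbounded number of agents, and they give a polynomial time algorithm when the number of agents \emph{and} firms is constant. We show that three agents, each interested in a single good, make the problem PPAD-hard under SPLC production (Theorem~\ref{thm.hard}). Three is optimal unless PPAD is easy, since every two-agent market, polybasic or not, can be solved exactly in polynomial time (Theorem~\ref{thm.two}). Finally, we remove the firms from the hard instances and obtain PPAD-hardness for three-agent exchange markets with PLC utilities (Theorem~\ref{thm.exch}). Devanur and Kannan \cite{DK} had asked for a polynomial time algorithm for PLC markets with a constant number of agents.

\subsection{Salient features}

The LCPs of \cite{Eaves,GMSV,GV} have a variable for the money spent on each segment. A general polyhedron has no segments, so we work with the polyhedron $P$ of attainable utility vectors. There the only non-linear terms in the equilibrium conditions are the products $e_i=\lambda_iu_i$ of an agent's welfare weight and her utility. We show that $P$ inherits the polybasic property, and that on each face of such a polyhedron the conditions become linear in $(\lambda,e)$. The algorithm pivots from face to face, and secondary rays are excluded by a short argument.

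This generality has a cost. A pivot takes polynomial time, but it requires solving linear programs (LPs) rather than updating one tableau. The algorithm runs on a piecewise-linear complementarity system; we do not claim that Lemke's scheme converges on the LCP of Theorem~\ref{thm.lcp}. We treat the polybasic property as a promise on the input.

The obstacle to hardness with few agents is that firms have no income effects. They can make one price a multiple of the maximum or minimum of two others, but these operations are monotone. We show that they nevertheless approximate a geometric mean with exponential accuracy. An arbitrary piecewise-linear circuit can then be simulated as a tiny deviation from a reference price, and three large firms amplify this deviation into the incomes of the agents.

\subsection{Related work}

The closest positive results are \cite{GV,GMV} and the work of Filos-Ratsikas, Hansen, H{\o}gh and Hollender \cite{FHHH}. The latter gives a simpler proof of PPAD membership for Leontief-free markets. It also treats SPLC utilities presented succinctly by Boolean circuits, an input model that we do not consider. Generalized network utilities were introduced by Garg, Tao and V\'egh \cite{GTV2} in a study of Nash welfare. General PLC markets are FIXP-hard \cite{GMVY}, but can be solved in polynomial time if the number of goods is constant \cite{DK,GK}. For a constant number of agents, exact algorithms were known for exchange markets with SPLC \cite{DK} or Leontief \cite{GMVY} utilities. For PLC utilities there is an approximation scheme with running time polynomial in $1/\eps$ \cite{GTV1}. This is consistent with our hardness results, which use exponential precision.

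Several of our tools are borrowed. Polybasic polyhedra are due to Fujishige, Makino, Takabatake and Kashiwabara \cite{FMTK}, who relate their faces to scaled base polyhedra. The same edge directions describe substitutes in the work of Baldwin and Klemperer \cite{BK}. Welfare weights go back to Negishi \cite{Neg}, and the bilinear system of Lemma~\ref{lem.char} to Wilson \cite{Wil} and Dantzig, Eaves and Gale \cite{DEG}. Updating the budgets of an Eisenberg-Gale program by the incomes it generates appears in \cite{JMS}. Eisenberg-Gale markets, whose budgets are fixed, are known to be rational over polymatroids \cite{JV} and for two agents \cite{CDV}. The lower bounds and the surplus variable in our complementarity system follow \cite{Eaves,GMSV,GV}. Following and orienting piecewise-linear paths is classical \cite{ES,Todd}, and rounding by an LP is as in \cite{EY}. Our reductions start from a theorem of Mehta \cite{Mehta}.

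\subsection{Organization of the paper}

Section~\ref{sec.model} fixes the model. Section~\ref{sec.poly} introduces polybasic markets and proves that the class is maximal. Sections~\ref{sec.char} and~\ref{sec.pl} derive the complementarity formulations, and Section~\ref{sec.alg} analyzes the algorithm. Two agents are treated in Section~\ref{sec.two}, and three in Section~\ref{sec.red}.

\section{The Arrow-Debreu Market Model}\label{sec.model}

A market has $n$ divisible goods, $m\ge2$ agents and finitely many firms. The production set $Y^f\subset\R^n$ of firm $f$ is a polyhedron that is downward closed, contains the origin and contains no line. Agent $i$ has an endowment $w^i\ge0$, shares $\theta^i_f\ge0$ with $\sum_i\theta^i_f=1$, and a non-decreasing PLC utility function $U^i:\R^n_+\to\R$. All data are rational, and $w=\sum_iw^i$.

An \emph{equilibrium} consists of prices $p\ge0$, plans $y^f$ and bundles $x^i\ge0$ such that
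\begin{enumerate}
\item $y^f$ maximizes $p\cdot y$ over $Y^f$;
\item $x^i$ maximizes $U^i(x)$ subject to $p\cdot x\le p\cdot w^i+\sum_f\theta^i_f\,p\cdot y^f$;
\item $\sum_ix^i\le w+\sum_fy^f$, with equality for each good of positive price.
\end{enumerate}

We describe agent $i$ by the reflected hypograph
\[Y^i=\{(-x,u)\in\R^{n+1}: x\ge0,\ u\le U^i(x)\}.\]
The index $k$ ranges over firms and agents. Each $Y^k$ is given as a coordinate projection of an explicit polyhedron $\{\xi_k:A_k\xi_k\le h_k\}$. This covers the usual descriptions by segments, networks or minima of affine functions. The \emph{size} of a rational object is its bit length, and $L$ is the size of the market. We write $a\circ b$ and $a/b$ for coordinatewise products and quotients, and $[\eps]$ for the vector $(\eps,\eps^2,\eps^3,\dots)$ of the appropriate dimension.

We use the standard size bounds and algorithms for rational polyhedra \cite{Sch} freely, and in particular the following.

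\begin{fact}\label{fact}
There is a polynomial $\phi$ such that the following hold for $0<\eps\le2^{-\phi(\ell)}$.
\begin{enumerate}
\item[(a)] If a point violates each constraint of a linear system of size $\ell$ by at most $\eps$, then the system has a solution within distance $2^{\phi(\ell)}\eps$ of the point.
\item[(b)] If $a$ has size at most $\ell$, then $a+[\eps]$ lies on no hyperplane of size at most $\ell$.
\end{enumerate}
\end{fact}

In (a), the least possible violation is the value of an LP of small size and must therefore be zero; the distance estimate is Hoffman's bound. Part (b) is Cauchy's bound on the non-zero roots of a polynomial.

\section{Markets with Polybasic Utility \& Polybasic Production}\label{sec.poly}

For a face $F$ of a polyhedron, let $\lin F$ be the linear subspace parallel to it. The normal cone of $F$ spans $(\lin F)^\perp$. Its relative interior consists of the vectors that \emph{expose} $F$, i.e., whose set of maximizers is exactly $F$.

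\begin{definition}
A polyhedron is \emph{polybasic} if, for each face $F$, the space $\lin F$ is spanned by vectors with at most two non-zero coordinates. A utility function $U^i$ is polybasic if $Y^i$ is. A market is polybasic if all its sets $Y^k$ are.
\end{definition}

If the polyhedron contains no line, then $\lin F$ is spanned by the bounded and unbounded edges of $F$. In that case it suffices to check edges.

\begin{lemma}\label{lem.closed}
Minkowski sums of polybasic polyhedra are polybasic, and so are their sections by hyperplanes $y_j=t$.
\end{lemma}
\begin{proof}
A face of a sum is a sum of faces, which gives the first claim. Let $y$ be in the relative interior of a face $F'$ of the section of $Y$, and let $F$ be the face of $Y$ with $y$ in its relative interior. Then $\lin F$ consists of the vectors $d$ with $y\pm\eps d\in Y$ for small $\eps$, and similarly for $F'$. Hence $\lin F'=\lin F\cap\{d_j=0\}$. If some generator $g$ of $\lin F$ has $g_j\ne0$, use it to eliminate coordinate $j$ from the other generators, and discard it. The remaining vectors span $\lin F'$, and each has at most two non-zero coordinates.
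\end{proof}

An arc that converts good $j$ to good $j'$ at a fixed rate, up to some capacity, is a polybasic segment or ray. A generalized flow network is obtained by adding up its arcs and the negative orthant, and fixing the coordinates of the internal nodes to zero. So SPLC, Leontief-free and generalized network utilities and production sets are polybasic.

For another family, let $B$ be a polymatroid and let $U(x)=\max\{\sum_jy_j:y\in B,\ y\le x\}$. Along an edge of $B$, either one coordinate changes, or two change by opposite amounts. So $\{(-y,\sum_jy_j):y\in B\}$ is polybasic, and hence so is $U$. Already $\min\{2,\sum_{j=1}^3\min(1,x_j)\}$ is not Leontief-free. Indeed, its suprema on one good and on two goods show that no segment could accept two goods, and then its supremum on three goods would be $3$.

\subsection{Sufficiency conditions}

Every market in this paper is assumed to satisfy the next two conditions.

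\begin{definition}[No production out of nothing]
The only non-negative vector in $\sum_fY^f$ is $0$.
\end{definition}

\begin{definition}[Strong connectivity]\label{def.sc}
Draw an arc $i\to i'$ between agents if there are recession directions $r^f$ of the sets $Y^f$, and a recession direction $(-x,\delta)$ of $Y^{i'}$ with $\delta>0$, such that $x\le w^i+\sum_fr^f$. The resulting graph is required to be strongly connected.
\end{definition}

For SPLC markets these follow from the conditions of the same names in \cite{GV}. In particular, a path from $i$ to $i'$ through non-satiated firms gives an arc $i\to i'$, by using the last segments of the firms. Strong connectivity implies that each $U^i$ is unbounded. By LP duality, an optimal bundle of agent $i$ therefore exhausts her budget and maximizes $\lambda_iU^i(x)-p\cdot x$ over $x\ge 0$, for some $\lambda_i>0$.

\subsection{Other polyhedra and irrationality}

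The side conditions in the next theorem are forced by the sufficiency conditions.

\begin{theorem}\label{thm.irr}
\begin{enumerate}
\item[(a)] Let $Y$ be a production set with $Y\cap\R^n_+=\{0\}$ that is not polybasic. Some market with linear utilities and the single firm $Y$ has no equilibrium with rational prices.
\item[(b)] Let $U$ be an unbounded utility function that is not polybasic. Some exchange market in which one agent has utility $U$, and all others are linear, has no equilibrium with rational prices.
\end{enumerate}
\end{theorem}
\begin{proof}
Both markets have agents $1,\dots,n$, where agent $j$ has utility $x_j$. These agents share a strictly positive endowment, and the firm if there is one, in proportion to a vector $\beta>0$. Equilibrium prices are then positive. They can be scaled so that $p\circ X=\beta$, where $X$ is the total consumption of these agents. We write $\beta(T)=\sum_{j\in T}\beta_j$.

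(a) Let $E$ be an edge whose rational direction $d$ has at least three non-zero coordinates. Its normal cone lies in $\R^n_+$ and spans $d^\perp$, so a rational $\bar p>0$ exposes $E$. As $\bar p\cdot d=0$, both signs occur in $d$. Split the support of $d$ into non-empty sets $T_1,T_2,T_3$, on each of which $d$ has constant sign. Choose a rational $\bar X>0$ with $\bar X_j=a_rd_j$ for $j\in T_r$, where $a_1,a_2,a_3$ are distinct. Take a rational $\bar y$ in the relative interior of $E$. Scale up $\bar X$ until $w=\bar X-\bar y>0$, and put $\bar\beta=\bar p\circ\bar X$.

A point $X>0$ of $w+Y$ gives an equilibrium iff it maximizes the linear function with coefficients $p=\beta/X$ over $w+Y$. Equivalently, it maximizes $\sum_j\beta_j\log X_j$. So the equilibrium is unique. For $X=\bar X+td$ we have
\[p\cdot d=\sum_{r=1}^3\frac{\beta(T_r)}{a_r+t}=\frac{q_\beta(t)}{\prod_r(a_r+t)},
\qquad q_\beta(t)=\sum_r\beta(T_r)\prod_{s\ne r}(a_s+t).\]
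For $\beta=\bar\beta$ the left side vanishes at $t=0$ and has negative derivative. Hence $q_{\bar\beta}=\alpha t^2+\gamma t$ with $\alpha>0$ and $\gamma\neq0$. The three products form a basis of the polynomials of degree at most two. So for each small rational $\rho$ there is a rational $\beta$ near $\bar\beta$ with $q_\beta=q_{\bar\beta}-\rho$. Choose $\rho$ so that $\gamma^2+4\alpha\rho$ is not a rational square. Then $q_\beta$ has an irrational root $t$ near $0$. For this $t$, the point $\bar y+td$ lies on $E$. The vector $p$ is near $\bar p$ and orthogonal to $d$, so it exposes $E$. This is therefore the equilibrium. For $j\in T_1$ and $j'\in T_2$, the ratio $p_j/p_{j'}$ is a rational multiple of $(a_2+t)/(a_1+t)$, which is irrational.

(b) Let $E$ be an edge whose rational direction $(-d,d_0)$ has at least three non-zero coordinates. As before, a rational $(\bar p,1)>0$ exposes it. Let $(-\bar x,U(\bar x))$ be a rational point in its relative interior; then $\bar x$ is positive on the support of $d$. Agent $0$ has utility $U$ and endowment $\bar x+\omega$, and the others share $\bar X-\omega$. Here $\bar X>0$ is chosen below, $\omega$ is supported within the support of $d$, and $(\beta,\omega)$ is near $(\bar\beta,0)$, where $\bar\beta=\bar p\circ\bar X$. If $d_0=0$ we take $\omega=0$.

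We claim that in every equilibrium agent $0$ buys a bundle of the form $x=\bar x-td$, so that $X=\bar X+td$. Endowments are affordable, so $U(x)\ge U(\bar x+\omega)$ and $\sum_j\beta_j\log X_j\ge\sum_j\beta_j\log(\bar X_j-\omega_j)$. Consider a limit of equilibria as $(\beta,\omega)\to(\bar\beta,0)$. The first inequality gives $\bar p\cdot x\ge\bar p\cdot\bar x$, i.e., $\bar p\cdot X\le\bar p\cdot\bar X$. The second then forces $X=\bar X$. So we may assume that $(x,p)$ is arbitrarily close to $(\bar x,\bar p)$. The face exposed by $(p,\lambda_0)$ contains $(-x,U(x))$. By closeness it contains $(-\bar x,U(\bar x))$, and hence $E$. Thus $p\cdot d=\lambda_0d_0$. If $d_0\ne0$, then $\lambda_0$ is near $1$ and $(p,\lambda_0)$ exposes $E$. If $d_0=0$, then $(p,1)$ exposes $E$, while $p\cdot x=p\cdot\bar x$ and $U(x)\ge U(\bar x)$. In both cases $(-x,U(x))\in E$, as claimed.

If $d_0=0$, choose $\bar X$ and $\beta$ as in (a). Then $p\cdot d=0$ makes $t$ a root of $q_\beta$. If $d_0\ne0$, split the support of $d$ into two non-empty sets $T_1,T_2$ of constant sign. On $T_r$ put $\bar X_j=a_rd_j$ and $\omega_j=\nu_rd_j$, with $a_1\ne a_2$, and let $\beta=\bar\beta$. The budget equation $p\cdot(td+\omega)=0$ reads
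\[\beta(T_1)(t+\nu_1)(a_2+t)+\beta(T_2)(t+\nu_2)(a_1+t)=0.\]
By a small rational choice of $\nu$ we can shift the constant term of this quadratic by any small rational amount, keeping its other terms. We do this so that it has no rational root. In both cases $t$ is irrational, and so is a price ratio.
\end{proof}

\section{Equilibrium Characterization and LCP Formulation}\label{sec.char}

Adding constants to the utilities, we assume that $U^i(0)=1$. Let $\xi=(\xi_k)_k$. Write $A\xi\le b$ for the constraints $A_k\xi_k\le h_k$ together with the \emph{goods rows} $\sum_ix^i-\sum_fy^f\le w$. Let $D\xi=(u_1,\dots,u_m)$ be the utility coordinates. Define
\[P=\{D\xi:A\xi\le b\},\qquad \LP(\lambda):\quad\max\ \lambda\cdot D\xi\quad\text{subject to}\quad A\xi\le b.\]
A dual solution is a vector $\mu\ge0$ with $A^T\mu=D^T\lambda$. We denote its part on the goods rows by $p$, and its other parts by $\mu_k$. Write $b=\sum_ib^i$, where $b^i$ has $w^i$ on the goods rows, $\theta^i_fh_f$ on the rows of firm $f$, $h_i$ on the rows of agent $i$, and zero elsewhere.

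\begin{lemma}\label{lem.char}
The equilibria are exactly the tuples $(p,x,y)$ obtained from a vector $\lambda>0$ and optimal primal and dual solutions $\xi,\mu$ of $\LP(\lambda)$ that satisfy $\lambda_iu_i=\mu\cdot b^i$ for all $i$.
\end{lemma}
\begin{proof}
Consider the individual LPs $\max p\cdot y^f$ over $Y^f$ and $\max(\lambda_iu_i-p\cdot x^i)$ over $Y^i$, with values $\pi_f$ and $\pi_i$. The dual constraints of $\LP(\lambda)$ say that each $\mu_k$ is dual feasible for the LP of $k$. By complementary slackness, $\xi$ and $\mu$ are optimal iff the market clears and each pair $\xi_k,\mu_k$ is optimal for the LP of $k$. In that case $u_i=U^i(x^i)$ and
\begin{equation}\label{eq.inc}
\mu\cdot b^i=p\cdot w^i+\sum_f\theta^i_f\pi_f+\pi_i,\qquad\pi_i=\lambda_iu_i-p\cdot x^i.
\end{equation}
So $\lambda_iu_i=\mu\cdot b^i$ says that $i$ spends exactly her income. A bundle that does this and maximizes $\lambda_iU^i(x)-p\cdot x$ is optimal for her. The converse was noted after Definition~\ref{def.sc}.
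\end{proof}

\begin{lemma}\label{lem.bound}
There is a number $K=2^{\poly(L)}$ such that, for all $\lambda>0$, optimal solutions of $\LP(\lambda)$ satisfy
\[1\le u_i\le K,\qquad\mu\cdot b^i\ge0,\qquad\mu\cdot b^i\ge\lambda_{i'}/K\ \text{ for each arc }i\to i'.\]
The same $K$ works if agent $1$ receives up to one more unit of each good.
\end{lemma}
\begin{proof}
Total consumption lies in $\R^n_+\cap(w+\one+\sum_fY^f-\R^n_+)$. This polyhedron is bounded, as there is no production out of nothing. Hence $1\le u_i\le2^{\poly(L)}$. Each arc has a witness with $\delta\ge2^{-\poly(L)}$, since the witnesses are the solutions of a linear system. The values $\pi_k$ are finite, so $p\cdot r^f\le0$ and $\lambda_{i'}\delta\le p\cdot x\le p\cdot w^i$. They are also non-negative, so $\mu\cdot b^i\ge p\cdot w^i\ge0$ by (\ref{eq.inc}).
\end{proof}

\noindent\textbf{Pareto faces.} For $\lambda>0$, let $G(\lambda)$ be the face of $P$ exposed by $\lambda$. We call these the \emph{Pareto faces}. They are polytopes in $[1,K]^m$, and their non-empty faces are again Pareto faces. We name a Pareto face $G$ by the set $J(G)$ of rows that are tight at every feasible $\xi$ with $D\xi\in G$. For $J=J(G)$ we have $G=\{D\xi:A\xi\le b,\ A_J\xi=b_J\}$. By complementary slackness, the system
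\begin{equation}\label{eq.dual}
\mu\ge0,\qquad\mu=0\text{ outside }J,\qquad A^T\mu=D^T\lambda
\end{equation}
says exactly that $\lambda$ is in the normal cone $N(G)$ and that $\mu$ is an optimal dual solution of $\LP(\lambda)$.

Names can be recognized by linear programming. By strict complementarity, $J$ is a name iff two conditions hold: some feasible $\xi$ is tight on exactly the rows in $J$, and (\ref{eq.dual}) has a solution with $\lambda\ge\one$ and $\mu_J\ge\one$.

\begin{lemma}\label{lem.P}
If the market is polybasic, or if $m=2$, then $P$ is polybasic.
\end{lemma}
\begin{proof}
Every polyhedron in $\R^2$ is polybasic. In the other case, embed all the sets $Y^k$ in $\R^{n+m}$, giving each agent her own utility coordinate. Then $P=\{u:(-w,u)\in\sum_kY^k\}$, and Lemma~\ref{lem.closed} applies.
\end{proof}

\noindent\textbf{Linearization.} For a Pareto face $G$, let
\[\Omega_G=\{(\lambda,\mu,e):(\lambda,\mu)\text{ satisfies (\ref{eq.dual}), and }e=\lambda\circ u\text{ for some }u\in G\}.\]

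\begin{lemma}\label{lem.lin}
Suppose that $P$ is polybasic.
\begin{enumerate}
\item[(a)] $\Omega_G$ is the projection of a polyhedral cone that can be computed from $J(G)$ in time $\poly(L)$.
\item[(b)] The map $(\lambda,u)\mapsto e=\lambda\circ u$ is a homeomorphism from the positive pairs in $\operatorname{span}N(G)\times\operatorname{aff}G$ onto the open positive orthant. Under its inverse, $\lambda$ is a linear function of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compute some $\bar\lambda>0$ in $N(G)$. It is orthogonal to $\lin G$. So each vector of $\lin G$ with at most two non-zero coordinates is a multiple of some $d_{ii'}=\chi_i/\bar\lambda_i-\chi_{i'}/\bar\lambda_{i'}$, where the $\chi_i$ are unit vectors. The relation $d_{ii'}\in\lin G$ is an equivalence relation on the agents; call its classes \emph{blocks}. Since $P$ is polybasic,
\[\lin G=\{d:\bar\lambda_B\cdot d_B=0\text{ for every block }B\}.\]
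So $\operatorname{aff}G$ is defined by equations $\bar\lambda_B\cdot u_B=\rho_B$ with $\rho_B>0$. The span of $N(G)$ consists of the vectors with $\lambda_B=t_B\bar\lambda_B$ for some scalars $t_B$. If $e=\lambda\circ u$, then $t_B=\sum_{i\in B}e_i/\rho_B$. Conversely, for any $e>0$ this formula defines a $\lambda>0$ with $e/\lambda\in\operatorname{aff}G$. This proves (b).

Next we show that $G$ is the product of its projections $G_B$. Each edge of $G$ is parallel to some $d_{ii'}$, so it changes only one block. Let a vertex $u$ maximize $c\cdot u$ over $G$. No edge at $u$ increases $c\cdot u$, so none increases $c_B\cdot u_B$. Hence $u$ maximizes $c_B\cdot u_B$ for every $B$. Thus $G$ and $\prod_BG_B$ have the same support function, and are equal.

Consequently, for $\lambda\in N(G)$, we have $e\in\lambda\circ G$ iff $e_B/\bar\lambda_B\in t_BG_B$ for every $B$. So $\Omega_G$ is described by (\ref{eq.dual}) and the following linear constraints, in additional variables $t_B\ge0$ and $\xi^B$ for each block:
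\[\lambda_B=t_B\bar\lambda_B,\qquad A\xi^B\le t_Bb,\qquad A_J\xi^B=t_Bb_J,\qquad e_B=\bar\lambda_B\circ(D\xi^B)_B.\]
When $t_B=0$ these force $e_B=0$, as they should, because $G$ is bounded.
\end{proof}

We obtain one linear system of size $\poly(L)$ for each Pareto face:
\[\EQ(G):\qquad(\lambda,\mu,e)\in\Omega_G,\qquad\lambda\ge\one,\qquad e_i=\mu\cdot b^i\ \text{ for all }i.\]
A solution yields the prices $p$. The corresponding allocations are the feasible $\xi$ with $D\xi=e/\lambda$.

\begin{theorem}\label{thm.lcp}
Let the market be polybasic or have two agents. Up to scaling, its equilibria are exactly those given by the solutions of the systems $\EQ(G)$. The union of these solution sets is the projection of the solution set of a single LCP, which can be computed in polynomial time.
\end{theorem}
\begin{proof}
The first claim follows from Lemmas~\ref{lem.char}, \ref{lem.P} and~\ref{lem.lin}. The second uses a standard encoding. Every Pareto face is exposed by a positive integer vector of size $\poly(L)$. A Boolean circuit of polynomial size maps such a vector to the system $\EQ(G)$, written as $(M^+-M^-)\zeta\le q^+-q^-$, $\zeta\ge0$. Here the data are non-negative integers padded to fixed dimensions, and $\zeta$ begins with $(\lambda,\mu,e)$.

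Represent each wire by a variable $\beta\ge0$ complementary to $1-\beta\ge0$, and each gate by linear inequalities. The product of an output bit $\beta$ with a variable $\zeta_j$ equals $\zeta'$, where $\zeta_j=\zeta'+\zeta''$, the variable $\zeta'\ge0$ is complementary to $1-\beta$, and $\zeta''\ge0$ is complementary to $\beta$. The system output by the circuit is linear in these products and the bits. To reach the standard form of an LCP, pair each unpaired inequality with a new dummy variable, and each unpaired variable with the inequality $0\le0$.
\end{proof}

\section{Piecewise-Linear Complementarity}\label{sec.pl}

In this section and the next, the market is polybasic. We remove degeneracy using three numbers $1>\eps_1>\eps_2>\eps_3>0$. Each is chosen exponentially small in the size of all the preceding data, so all three have size $\poly(L)$. First, add $[\eps_1]$ to the endowment of agent $1$. Until Lemma~\ref{lem.round}, all notation refers to this perturbed market.

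\begin{lemma}\label{lem.unique}
Let $g$ be supported on rows that are tight at some feasible $\xi$, and let $A^Tg=0$. Then $g$ vanishes on the goods rows, and $g\cdot b^i=0$ for all $i$.
\end{lemma}
\begin{proof}
The matrix $A$ is not perturbed. So for fixed $\xi$ these vectors have a basis of size $\poly(L)$, independently of $\eps_1$, and it suffices to consider a basis vector. We have $g\cdot b=g^TA\xi=0$. If $g$ were non-zero on the goods rows, this would put $[\eps_1]$ on a hyperplane excluded by Fact~\ref{fact}(b). Hence $g_k^TA_k=0$ for each $k$, and so $g_k\cdot h_k=g_k^TA_k\xi_k=0$.
\end{proof}

The \emph{cell} of a Pareto face $G$ is the polyhedral cone $E_G=\{\lambda\circ u:\lambda\in N(G),\ u\in G\}$.

\begin{lemma}\label{lem.cells}
Each $e>0$ equals $\lambda\circ u$ for a unique pair with $\lambda>0$ and $u\in G(\lambda)$. Let $G^+(e)=G(\lambda)$, and let $G^-(e)$ be the smallest face containing $u$. Then $e\in E_G$ iff $G^-(e)\subseteq G\subseteq G^+(e)$. Every cell is full-dimensional, and $e$ is interior to $E_G$ iff $G^-(e)=G=G^+(e)$.
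\end{lemma}
\begin{proof}
A positive $u\in P$ lies in $G(e/u)$ iff it maximizes $\sum_ie_i\log u_i$. A maximizer exists since $P\cap\R^m_+$ is compact and contains $\one$. It is unique by strict concavity. The second claim restates the conditions $u\in G$ and $\lambda\in N(G)$. By Lemma~\ref{lem.lin}(b), $e$ is interior to $E_G$ iff $u$ and $\lambda$ are in the relative interiors of $G$ and $N(G)$. This gives the remaining claims.
\end{proof}

Given $\lambda$ and $u$, both faces can be found by linear programming. The name of $G^+(e)$ is the set of rows tight at all optima of $\LP(\lambda)$. The name of $G^-(e)$ is the set of rows tight at all feasible $\xi$ with $D\xi=u$.

For $e>0$, take $\lambda$ as in Lemma~\ref{lem.cells} and an optimal dual solution $\mu$ of $\LP(\lambda)$. Define
\[\Phi_i(e)=\mu\cdot b^i.\]
By Lemma~\ref{lem.unique}, for $\mu$ supported on $J(G)$ this quantity is a linear function of $A^T\mu=D^T\lambda$. So $\Phi$ is well defined. By Lemma~\ref{lem.lin}(b), it agrees on each cell with a linear map computable from $J(G)$. In particular it is continuous. By Lemma~\ref{lem.char}, its fixed points give the equilibria. LP duality and Lemma~\ref{lem.bound} give
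\begin{equation}\label{eq.phi}
\Phi(e)\ge0,\qquad\sum_i\Phi_i(e)=\sum_ie_i,\qquad e_{i'}\le K^2\Phi_i(e)\ \text{ for each arc }i\to i'.
\end{equation}

Let $c=\one+[\eps_2]$ and $\eta=[\eps_3]$. The algorithm moves among the solutions of
\begin{equation}\label{eq.lcp}
e\ge c,\qquad s=e-\Phi(e)+\eta+z\one\ge0,\qquad(e-c)\cdot s=0,\qquad z\ge0.
\end{equation}
Put $v=e-c-s$, so that $e=c+v^+$ and $s=v^-$. Then (\ref{eq.lcp}) says that $z\ge0$ and
\[\Psi(v,z):=\Phi(c+v^+)-c-v-z\one=\eta.\]
For a Pareto face $G$ and a set $S$ of agents, define the \emph{region}
\[R(G,S)=\{(v,z):z\ge0,\ \ v_i\ge0\text{ for }i\in S,\ \ v_i\le0\text{ for }i\notin S,\ \ c+v^+\in E_G\}.\]
On a region $R$, the map $\Psi$ agrees with an affine map $\Psi_R:\R^{m+1}\to\R^m$.

\begin{lemma}\label{lem.path}
The solutions of (\ref{eq.lcp}) in $R=R(G,S)$, if there are any, form a ray or a segment of positive length. At each endpoint exactly one of the following holds, and the segment or ray is transversal to the corresponding facet of $R$.
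\begin{enumerate}
\item $z=0$.
\item $v_i=0$ for exactly one $i$. The regions containing the point are $R(G,S)$ and $R(G,S\triangle\{i\})$.
\item $e$ is on the boundary of $E_G$. The regions containing the point are $R(G^-(e),S)$ and $R(G^+(e),S)$, and $G^-(e)\ne G^+(e)$.
\end{enumerate}
In cases 2 and 3 the point is an endpoint in both regions.
\end{lemma}
\begin{proof}
A \emph{wall} is a hyperplane $a\cdot e=0$ spanned by a facet of a cell. Its size is polynomial in that of the perturbed market. By Fact~\ref{fact}(b), $c$ is orthogonal to no wall normal $a$, and to no non-zero vector $a'_ia-a_ia'$ formed from two wall normals.

Fix $S$. Consider the conditions $z=0$, $v_i=0$ for each $i$, and $a\cdot c+a_S\cdot v_S=0$ for each wall. Each of them defines a hyperplane in $(v,z)$-space or the empty set. These hyperplanes are distinct. Indeed, those coming from walls miss the origin. If two walls gave the same one, then $(a'_ia-a_ia')\cdot c=0$ for some $i\in S$ with $a'_i\ne0$, and the walls would coincide.

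Let $X$ be the whole space, one of these hyperplanes, or the intersection of two of them. By the choice of $\eps_3$ and Fact~\ref{fact}(b), $\Psi_R(X)$ is either all of $\R^m$ or misses $\eta$. So if $R$ contains a solution, then $\Psi_R^{-1}(\eta)$ is a line. This line lies in none of the hyperplanes, and meets at most one of them at any point. As $R$ contains no line, the first two claims follow.

In case 2, $e$ is on no wall, so it lies in only one cell. In case 3, no $v_i$ is zero and $e$ is on exactly one wall. This wall cuts a small ball around $e$ into two open halves, each interior to a single cell. Cells are convex and full-dimensional, so at most two of them contain $e$. By Lemma~\ref{lem.cells}, these are the cells of the distinct faces $G^-(e)$ and $G^+(e)$. In both cases the point is on the boundary of both regions, so it is an endpoint in both by transversality.
\end{proof}

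\section{Algorithm}\label{sec.alg}

The point $c$ is on no wall, so it lies in exactly one cell $E_{G_0}$. The solutions in $R(G_0,\emptyset)$ have $e=c$, and exist for all large $z$. They form the \emph{primary ray}.

The face $G_0$ can be found in polynomial time. Let $(\lambda,u)$ be the pair with $\lambda\circ u=c$. By the formula in Lemma~\ref{lem.lin}, $u$ is rational and of polynomial size. It maximizes $\sum_ic_i\log u_i$ over the polytope $P\cap[\frac12,K]^m$, on which this function is strongly concave with modulus $1/K^2$. The ellipsoid method \cite{GLS} therefore approximates $u$ to polynomially many bits, and continued fractions recover it exactly. Then $G_0=G(c/u)$.

\begin{table}[ht]
\centering
\caption{Complementary pivot algorithm for polybasic markets}\label{tab.alg}
\begin{tabular}{|l|}\hline
Set $(G,S)\leftarrow(G_0,\emptyset)$, and go to the endpoint of the primary ray.\\
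\textbf{While} $z>0$ \textbf{do}\\
\quad\textbf{If} $v_i=0$ for some $i$, \textbf{then} replace $S$ by $S\triangle\{i\}$.\\
\quad\textbf{Else} replace $G$ by the other one of $G^-(e)$ and $G^+(e)$.\\
\quad Go to the other endpoint of the solution segment in $R(G,S)$.\\
Let $G^*$ be the face exposed by the current $\lambda$ in the \emph{unperturbed} market.\\
Solve $\EQ(G^*)$ for the unperturbed market, and output the equilibrium.\\ \hline
\end{tabular}
\end{table}

To justify Table~\ref{tab.alg}, we show that the other endpoint always exists and that the last system is feasible.

\subsection{No secondary rays}

\begin{lemma}\label{lem.rays}
Every solution of (\ref{eq.lcp}) has $e_i\le2(3mK^2)^m$ for all $i$. The solutions in regions with $S\ne\emptyset$ form a bounded set.
\end{lemma}
\begin{proof}
By (\ref{eq.phi}), $\sum_is_i=\sum_i\eta_i+mz>0$. So some agent $i_0$ has $e_{i_0}=c_{i_0}\le2$. For $i\in S$ we have $\Phi_i(e)-e_i=\eta_i+z>0$. For $i\notin S$ we have $\Phi_i(e)-e_i\ge-c_i\ge-2$. These differences sum to zero, so each is at most $2m$. In particular, $z\le2m$ if $S\ne\emptyset$. For an arc $i\to i'$ we get $e_{i'}\le K^2(e_i+2m)\le3mK^2e_i$. Every agent is reachable from $i_0$, and the bound on $e$ follows. Bounds on $e$ and $z$ also bound $s$.
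\end{proof}

\subsection{Rationality, membership in PPAD and oddness}

\begin{lemma}\label{lem.round}
Consider any solution of (\ref{eq.lcp}) with $z=0$, and let $\lambda$ be its vector of weights. Let $G^*$ be the face exposed by $\lambda$ in the unperturbed market. Then $\EQ(G^*)$ is feasible.
\end{lemma}
\begin{proof}
In this proof tildes mark the perturbed market, and all bounds $2^{\poly(L)}$ are independent of the $\eps$'s. Lemmas~\ref{lem.bound} and~\ref{lem.rays} give $1/K\le\lambda_i\le2^{\poly(L)}$. Let $\tilde\xi$ be an optimum of the perturbed $\LP(\lambda)$ with $e=\lambda\circ D\tilde\xi$, and let $\mu$ be a basic optimal dual solution. The dual constraints are not perturbed, so $\|\mu\|_1\le2^{\poly(L)}$. Since $\sum_is_i=\sum_i\eta_i$, we have $|e_i-\mu\cdot\tilde b^i|=|s_i-\eta_i|\le m\eps_3$.

Let $J$ be the support of $\mu$. The point $\tilde\xi$ violates the system $A\xi\le b$, $A_J\xi=b_J$ by at most $\eps_1$. By Fact~\ref{fact}(a), this system has a solution $\xi$ within distance $2^{\poly(L)}\eps_1$ of $\tilde\xi$. By complementary slackness, $\xi$ and $\mu$ are optimal for the unperturbed $\LP(\lambda)$. So the point $K(\lambda,\mu,\lambda\circ D\xi)$ lies in $\Omega_{G^*}$ and has all weights at least $1$. It violates the remaining equations of $\EQ(G^*)$ by at most $2^{\poly(L)}\eps_1$. The size of $\EQ(G^*)$ is $\poly(L)$ independently of $\eps_1$, so Fact~\ref{fact}(a) applies once more.
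\end{proof}

\begin{theorem}\label{thm.alg}
Every polybasic market that satisfies strong connectivity and no production out of nothing has a rational equilibrium of polynomial size. The algorithm in Table~\ref{tab.alg} finds one, and each of its steps takes polynomial time.
\end{theorem}
\begin{proof}
Form a graph on the finitely many regions that contain solutions, joining two regions if they share an endpoint. By Lemma~\ref{lem.path}, it is a union of paths and cycles. The algorithm follows the path that starts with the primary ray. By Lemma~\ref{lem.rays} there is no other ray, so this path ends at a point with $z=0$. Lemma~\ref{lem.round} and Theorem~\ref{thm.lcp} then give the equilibrium. The solutions in a region are described by a linear system that is computed from $(J(G),S)$ in polynomial time. So each pivot takes polynomially many LPs of polynomial size.
\end{proof}

\begin{theorem}\label{thm.ppad}
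Under the same conditions, computing an exact equilibrium of a polybasic market is in PPAD.
\end{theorem}
\begin{proof}
The nodes $(J(G),S)$ of the above graph can be recognized, and their neighbors found, in polynomial time. Every end of a path, other than the primary ray, yields an equilibrium by Lemma~\ref{lem.round}. It remains to orient the paths locally.

Let $M_R$ be the $m\times(m+1)$ matrix of $\Psi_R$. Define $d_R$ by $d_R\cdot x=\det\binom{M_R}{x^T}$ for all $x$. This vector spans the kernel of $M_R$, and we orient the segment in $R$ along it. Suppose that $R$ and $R'$ share an endpoint, on a facet with normal $a$. Their affine maps agree on the hyperplane of this facet, so $M_{R'}=M_R+ga^T$ for some $g$. Row operations give $d_R\cdot a=d_{R'}\cdot a$, and this number is non-zero by transversality. Hence $d_R$ leaves $R$ at this point iff $d_{R'}$ enters $R'$. Reversing all orientations if necessary, we make the primary ray a source.
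\end{proof}

Call the original market \emph{non-degenerate} if two conditions hold. First, the conclusion of Lemma~\ref{lem.unique} holds without perturbation, so that $\Phi$ is defined for it. Second, $\Phi$ has finitely many fixed points with $\sum_ie_i=1$, each interior to a cell.

\begin{theorem}\label{thm.odd}
Up to scaling, a non-degenerate polybasic market has an odd number of equilibrium price vectors.
\end{theorem}
\begin{proof}
A fixed point determines $\lambda$, which determines $p\ne0$ by Lemma~\ref{lem.unique}. Conversely, equilibrium prices $p$ determine $u$ and a convex set of vectors $\lambda$, no two of which are proportional. By finiteness this set is a single point. So it suffices to count the fixed points in the simplex. The map $\Phi$ is Lipschitz, so it extends to a self-map of the closed simplex that satisfies (\ref{eq.phi}). By (\ref{eq.phi}) and strong connectivity, there is no fixed point on the boundary. Each fixed point is isolated and $\Phi$ is affine near it, so its index is $\pm1$. By the Lefschetz-Hopf theorem the indices sum to $1$.
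\end{proof}

\section{Polynomial Bound for Two Agents}\label{sec.two}

\begin{theorem}\label{thm.two}
Consider a market with two agents, arbitrary PLC utilities and any number of polyhedral firms, satisfying the sufficiency conditions. It has a rational equilibrium, and one can be computed in polynomial time.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem.P} and~\ref{lem.lin}, the part of $\Omega_G$ with $\lambda>0$ is convex. Consider on it the linear function $e_1-\mu\cdot b^1=-(e_2-\mu\cdot b^2)$. If it vanishes somewhere, then $\EQ(G)$ is feasible, and we stop as soon as we meet such a face. Otherwise it has a constant sign, which we call the sign of $G$. Nested faces $G'\subseteq G$ cannot have opposite signs, as we see by taking $\lambda$ exposing $G$ and $u\in G'$.

Let $G_t=G((1,t))$. For $t^-=1/(2K^2)$, Lemma~\ref{lem.bound} gives $\mu\cdot b^2\ge1/K>e_2$, so $G_{t^-}$ is positive. Similarly, $G_{t^+}$ is negative for $t^+=2K^2$. Bisect the interval $[t^-,t^+]$, preserving these signs. The values of $t$ that expose edges have size $\poly(L)$. So after $\poly(L)$ steps the interval contains at most one of them. The faces $G_{t^-}$ and $G_{t^+}$ are not nested, so they must now be the two vertices of an edge $G$. This edge can have neither sign, and hence $\EQ(G)$ is feasible.
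\end{proof}

\section{Reduction: Fixed Points to Three Agents}\label{sec.red}

Mehta \cite{Mehta} proved that the following problem is PPAD-hard. We are given a circuit with rational constants, whose gates are $\max$, $+$ and multiplication by a rational constant, and which computes a map $F:[0,1]^2\to[0,1]^2$. We must find a fixed point of $F$.

Extend $F$ to $\R^2$ by truncating its inputs to $[0,1]$. For a suitable $\eps\in(0,1)$ of polynomial size, it suffices to know polynomially many bits of a point with $\|x-F(x)\|_\infty\le\eps$. To see this, replace $x$ by a close rational point, using the fact that $F$ is $2^{\poly}$-Lipschitz. Record the larger argument of each $\max$ gate there. The linear system stating that these choices are valid and that $x=F(x)$ is nearly satisfied, so it has a solution by Fact~\ref{fact}(a).

Goods $1,2,3$ will be called \emph{terminals}. Let $\ell_j=\log_2p_j$. The prices encode the point $x=(\ell_1-\ell_3,\ell_2-\ell_3)$. Put
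\[g_1=x_1-F_1(x),\qquad g_2=x_2-F_2(x),\qquad g_3=0,\qquad r=(\ell_1+\ell_2+2\ell_3)/4.\]
Since $F$ takes values in $[0,1]^2$, any terminals $i,j$ with $\ell_i-\ell_j=2$ satisfy $g_i-g_j\ge1$.

\subsection{A monotone circuit}

\begin{lemma}\label{lem.circ}
In polynomial time we can compute a rational $\sigma\in(0,1]$ and a circuit with the following properties, where $\tau=\sigma\eps/3$. Its inputs are $p_1,p_2,p_3>0$. Its gates $v=4,\dots,n$ have the form
\begin{equation}\label{eq.gate}
p_v=\alpha_v\max(p_a,p_b)\quad\text{or}\quad p_v=\alpha_v\min(p_a,p_b),
\end{equation}
with $a,b<v$, possibly equal, and rational $\alpha_v\in[1/8,8]$. There are distinct gates $o_1,o_2,o_3$ such that $|\ell_{o_i}-r-\sigma g_i|\le\tau$ whenever the inputs are within a factor $4$ of each other.
\end{lemma}
\begin{proof}
We work with logarithms, so the available operations are $\max$, $\min$ and adding a constant. At first we also allow convex combinations with fixed rational coefficients. In particular, $r$ is available.

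Say that a function $h$ is \emph{represented at scale} $\sigma>0$ if two gates have the values $r+\sigma h$ and $r-\sigma h$. Taking convex combinations with $r$ lowers the scale at will. The input $x_1$ is represented at scale $1/4$ by $(2\ell_1+\ell_2+\ell_3)/4$ and $(\ell_2+3\ell_3)/4$, and $x_2$ is symmetric. The constants $1$ and $0$ are represented at scale $1$ by $r\pm1$ and by $r$. For $\zeta\ne0$, the gates for $h$ represent $\zeta h$ at scale $\sigma/|\zeta|$, after a swap if $\zeta<0$. Now let $h$ and $h'$ have a common scale $\sigma$. Averaging corresponding gates represents $h+h'$ at scale $\sigma/2$. Also, $r+\sigma\max(h,h')$ is the maximum of two gates, and $r-\sigma\max(h,h')$ is the minimum of the other two.

Thus $g_1,g_2,g_3$ can be represented at a common scale $\sigma\le1$. Each new scale is an earlier one multiplied by $1$, $1/2$ or $1/|\zeta|$, so all scales have polynomial size. All values lie between $\min_{i\le3}\ell_i-1$ and $\max_{i\le3}\ell_i+1$, an interval of length at most $4$.

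Next we remove the convex combinations. After its coefficient is rounded to $T$ bits, a convex combination is a chain of $T$ averages. To average two numbers $y,y'$ with $|y-y'|\le\Delta$, replace them by
\[\max(y,y')-\Delta/4\qquad\text{and}\qquad\min(y,y')+\Delta/4.\]
The sum is unchanged, and the difference is now at most $\Delta/2$ in absolute value. Starting from $\Delta=8$, after $T$ rounds either number is within $8\cdot2^{-T}$ of the average. Finally, replace each additive constant, which lies in $[-2,2]$, by the logarithm of a rational number, with error at most $2^{-T}$.

All operations are $1$-Lipschitz in the maximum norm. So the error at any gate is at most the sum of the errors introduced, which is below $\tau<1$ for a polynomially large $T$. This also keeps the arguments of each average within distance $8$, as required.
\end{proof}

We always scale prices so that $p_3=1$. Put $\Gamma=8^n$ and $C=4n\Gamma^2/\tau$.

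\begin{lemma}\label{lem.decode}
Suppose that the terminal prices are positive and within a factor $4$ of each other, and that (\ref{eq.gate}) holds at every gate. Suppose also that, for all terminals $i,j$,
\begin{equation}\label{eq.star}
C(p_{o_i}-p_{o_j})\le2n\Gamma\quad\text{if no terminal costs $4p_i$ and no terminal costs $p_j/4$.}
\end{equation}
Then $\|x-F(x)\|_\infty\le\eps$.
\end{lemma}
\begin{proof}
The prices $p_1,\dots,p_n$ lie in $[1/\Gamma,\Gamma]$. If (\ref{eq.star}) applies to $i,j$, then $p_{o_i}/p_{o_j}\le1+\tau/2$. Hence $\ell_{o_i}-\ell_{o_j}\le\tau$, and $g_i-g_j\le3\tau/\sigma=\eps$. It would apply to any pair with $p_i=4p_j$, but such a pair has $g_i-g_j\ge1$. So there is no such pair, and (\ref{eq.star}) applies to all $i,j$. As $g_3=0$, we get $|g_1|,|g_2|\le\eps$.
\end{proof}

Let $s_v=100^{-v}$. Let $q_v=s_v$ for a $\max$ gate and $q_v=4s_v$ for a $\min$ gate. Both markets below enforce (\ref{eq.gate}) in the same way.

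\begin{claim}\label{cl.gate}
Let gate $v$ have arguments $a,b$, and let $y,y'\in[0,3s_v]$. Suppose that $y=3s_v$ if $\alpha_vp_a>p_v$, that $y=0$ if $\alpha_vp_a<p_v$, and that the same holds for $y'$ and $b$. Suppose that $y+y'\le q_v+s_v$, and that $y+y'\ge q_v$ if $p_v>0$. Then (\ref{eq.gate}) holds at $v$.
\end{claim}
\begin{proof}
If $p_v$ is smaller than the value in (\ref{eq.gate}), then $y+y'\ge q_v+2s_v$. If it is larger, then $p_v>0$ and $y+y'\le q_v-s_v$.
\end{proof}

\subsection{Linear utilities and SPLC production}

The market has goods $1,\dots,n$ and three agents. The utility of agent $i$ is the amount of terminal $i$ that she receives. Each firm converts one good to another at a fixed rate, up to a capacity on its input. There are three kinds of firms.
\begin{itemize}
\item For each gate $v$ with arguments $a,b$, two \emph{gate firms} convert $v$ to $a$ and $v$ to $b$. Each has rate $\alpha_v$ and capacity $3s_v$.
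\item For each ordered pair of distinct terminals, a \emph{converter} has rate $1/4$ and unlimited capacity.
\item For each $i\le3$, an \emph{amplifier} converts $o_i$ to $i$, with rate $\Gamma$ and capacity $C$.
\end{itemize}
The total endowment consists of one unit of each terminal, $q_v$ units of each gate good $v$, and $C$ further units of each $o_i$. Agent $i$ owns amplifier $i$. The endowment and all other firms are shared equally. The sufficiency conditions hold, also in the form given in \cite{GV}: every agent owns some of every terminal, and every production cycle consists of converters.

\begin{theorem}\label{thm.hard}
Computing an equilibrium of a market with three agents, linear utilities and SPLC production is PPAD-complete under the sufficiency conditions. This holds even if each agent wants a single good, and each firm has one input, one output and one segment of positive slope.
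\end{theorem}
\begin{proof}
Membership follows from Theorem~\ref{thm.ppad}. For hardness, we verify the hypotheses of Lemma~\ref{lem.decode} at an arbitrary equilibrium of the above market. Terminal prices are positive, since otherwise some agent has no optimal bundle. They are within a factor $4$ of each other, since otherwise some converter has unbounded profit.

If $p_v>\alpha_v\max(p_a,p_b)$ at some gate, then only an amplifier can buy $v$, and it buys at most $C$ units. So $v$ has a positive price and a surplus, which is impossible. Hence all prices are at most $4\cdot8^{n-3}<\Gamma/4$, and each amplifier runs at full capacity. The gate firms produce at most $\sum_{v'>v}48s_{v'}<s_v$ units of any good $v$. Therefore the amounts $y,y'$ converted by the two firms of gate $v$ satisfy the hypotheses of Claim~\ref{cl.gate}. So (\ref{eq.gate}) holds everywhere, and all prices are positive.

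Agent $i$ spends her whole income on good $i$, and no other agent buys it. She consumes $C\Gamma+\beta_i+\nu_i$ units. Here $\beta_i\in[1,2]$ comes from the endowment and the gate firms, and $\nu_i$ is the net output of the converters. Her income is $I+C(\Gamma p_i-p_{o_i})$, where $I$ is the same for all agents. Hence
\[Cp_{o_i}=I-p_i(\beta_i+\nu_i).\]
If no terminal costs $4p_i$, then no converter uses good $i$, so $\nu_i\ge0$. If no terminal costs $p_j/4$, then no converter produces good $j$, so $\nu_j\le0$. For such $i,j$ we get $C(p_{o_i}-p_{o_j})\le p_j\beta_j\le8$. This proves (\ref{eq.star}).
\end{proof}

\subsection{Exchange markets with PLC utilities}

We now remove the firms. Following an old device of McKenzie \cite{McK}, we turn capacity into a good. Keep goods $1,\dots,n$. For each gate firm $f$, converting $v$ to $a$, add a \emph{ticket} good $f$ with supply $3s_v$. The \emph{receiver} of this ticket is agent $a$ if $a\le3$, and agent $1$ otherwise. One of the other two agents is designated as its \emph{supplier}. The receiver counts a unit of the ticket as $\alpha_v$ units of $a$, and the supplier counts it as one unit of $v$. Let $\hat x^i_j$ be the amount of good $j$ in the bundle $x^i$ when tickets are counted in this way.

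Let $H^i_v=C+1$ if $v=o_i$, and $H^i_v=1$ otherwise. Define
\[U^i(x^i)=\hat x^i_i+\frac14\sum_{j\le3,\ j\ne i}x^i_j+M\min\Big\{0,\ \min_{4\le v\le n}(\hat x^i_v-H^i_v)\Big\}.\]
This is the minimum of $n-2$ non-decreasing affine functions. The supply of gate good $v$ is $\sum_iH^i_v-6s_v+q_v$. The gate goods, the tickets and one unit of each terminal are shared equally. Agent $i$ also owns $W$ further units of terminal $i$. The numbers $M\ge1$ and $W$, both of polynomial size, are fixed in the proof. All endowments are strictly positive, so an equilibrium exists \cite{AD}.

\begin{theorem}\label{thm.exch}
Computing an equilibrium of an exchange market with three agents is PPAD-hard, even if all endowments are positive and each utility is given explicitly as a minimum of non-decreasing affine functions. It is already hard to compute polynomially many bits of the price ratios of an equilibrium.
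\end{theorem}
\begin{proof}
Take an equilibrium, with weights $\lambda>0$ as in Lemma~\ref{lem.char}, and let $\lambda^*=\max_i\lambda_i$. We again verify the hypotheses of Lemma~\ref{lem.decode}.

\emph{Terminals.} For agent $i$ and a terminal $j\ne i$, we have $p_i\ge\lambda_i$ and $p_j\ge\lambda_i/4$. In each case equality holds if she buys the good. Every terminal is sold, so all terminal prices lie in $[\lambda^*/4,\lambda^*]$. Every other good costs at most $8M\lambda^*$. Let $W$ exceed $32M$ times the total supply of these other goods. Then each agent $i$ must buy some terminal, and this forces $\lambda_i=p_i$. Indeed, if she buys $j\ne i$, then $\lambda_i=4p_j\ge p_i$. In particular, $\lambda_i\in[1/4,4]$.

\emph{No shortfall.} Some allocation satisfies all the inequalities $\hat x^i_v\ge H^i_v$: give each ticket to its supplier, and make up the rest with gate goods. Suppose that the largest shortfall at the equilibrium is $\delta>0$. By Hoffman's bound, there is an allocation without shortfall in which the linear part of each $U^i$ changes by at most $\kappa\delta$. The constant $\kappa\le2^{\poly}$ depends only on the constraint matrix, and so not on $M$ or $W$. Moving to this allocation raises $\sum_i\lambda_iU^i$ by at least $M\delta/4-12\kappa\delta$. We take $M>48\kappa$, and this contradicts Lemma~\ref{lem.char}.

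\emph{Gates.} Tickets contribute at most $7s_v<1$ to $\hat x^i_v$, so every agent buys some of every gate good. Consider a ticket $f$ from $v$ to $a$. For the supplier it is a perfect substitute for $v$. So $p_f\ge p_v$, with equality if she holds any. Likewise $p_f\ge\alpha_vp_a$, with equality if the receiver holds any; for $a\le3$ this uses $\lambda_a=p_a$.

We proceed by induction on $v$, so the arguments of gate $v$ have positive prices. Then its two tickets have positive prices, and are held entirely by their suppliers and receivers. Let the receivers hold $y$ and $y'$. These satisfy the first hypothesis of Claim~\ref{cl.gate}. Tickets of later gates contribute some $\iota\in[0,s_v]$ to $\sum_i\hat x^i_v$, so
\[0\le\sum_i(\hat x^i_v-H^i_v)\le q_v+\iota-y-y'.\]
If $p_v>0$, both inequalities are tight, since no agent buys more of $v$ than she needs and $v$ is fully sold. So Claim~\ref{cl.gate} gives (\ref{eq.gate}) at $v$, and $p_v>0$.

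\emph{Budgets.} Gate goods now cost at most $\Gamma$, tickets cost at most $8\Gamma$, and $H^i_v-1\le x^i_v\le H^i_v$. So agent $i$ spends between $Cp_{o_i}$ and $Cp_{o_i}+n\Gamma$ on gate goods and tickets. Her income is $Wp_i+I$, where $I$ is the same for all agents. If no terminal costs $4p_i$, then she buys all of terminal $i$, so $Cp_{o_i}\le I$. If no terminal costs $p_j/4$, then agent $j$ buys no terminal other than $j$, so $I\le Cp_{o_j}+n\Gamma+4$. Together these prove (\ref{eq.star}).
\end{proof}

\end{document}
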